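\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ve}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\e}{e}
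\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}
\title[Rational points on linear sections of Grassmannians]{Density of rational points on\\ linear sections of Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $n\geq 5$, we establish the Manin--Peyre conjecture for every smooth linear section of $\Gr(2,n)$ over $\QQ$ whose codimension is at most $n/2$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper we settle the Manin--Peyre conjecture for a large class of Fano varieties of Picard number one. Let $n\geq 5$ and $1\leq R\leq n/2$, and let $A_1,\dots,A_R$ be skew-symmetric $n\times n$ integer matrices. Put $\omega_i(v,w)=w\cdot A_iv$ and $\omega=(\omega_1,\dots,\omega_R)$. The planes $\langle v,w\rangle$ for which
\begin{equation}\label{eq:system}
\omega_1(v,w)=\dots=\omega_R(v,w)=0
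\end{equation}
form a linear section $X$ of the Grassmannian $\Gr(2,n)$ in its Pl\"ucker embedding. We assume throughout that the scheme $X$ is smooth of codimension $R$. Then $\dim X=2n-4-R\geq 4$. By the Lefschetz theorem, $X$ is geometrically integral and its geometric Picard group is generated by $\mathcal{O}(1)$. The anticanonical bundle is $\mathcal{O}(s)$, where
$$
s=n-R\geq 3.
$$
Any norm $\|\cdot\|$ on $\bigwedge^2\RR^n$ gives an anticanonical height $H(x)=\|v\wedge w\|^s$, where $v,w$ is a basis for the integer points in the plane $x\in X(\QQ)$. For an open set $X^\circ\subset X$, put
$$
N(X^\circ,B)=\#\{x\in X^\circ(\QQ):H(x)\leq B\}.
$$
According to Manin \cite{FMT} and Peyre \cite{Peyre}, one should have $N(X^\circ,B)\sim c_XB$ once $X^\circ$ is small enough, for an explicit product of local densities $c_X$.

In general one cannot take $X^\circ=X$. Let $E_v$ be the span of $A_1v,\dots,A_Rv$ and put
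$$
D=\{v:\dim E_v<R\}.
$$
If $v\in D$ is non-zero and rational, then the planes in $X$ that contain $v$ form a projective space of dimension at least $s-1$, which already has $\gg B$ points of height at most $B$. The same is true of the planes inside a rational subspace of dimension $s$ on which $\omega$ vanishes. Our main result shows that the prediction is correct away from a closed subset, which is described explicitly in Section \ref{s:road}.

\begin{theorem}\label{t:main}
Let $n\geq 5$ and let $X\subset\Gr(2,n)$ be a smooth linear section over $\QQ$ of codimension $R$, with $1\leq R\leq n/2$. Then there is a proper closed subset $Z\subset X$ such that
$$
N(X^\circ,B)\sim c_XB\qquad (B\to\infty),
$$
for every non-empty open set $X^\circ\subset X\setminus Z$. Here $c_X>0$ is Peyre's constant.
\end{theorem}

The Grassmannian itself was treated by Schmidt \cite{Schmidt}. When $R=1$ and $n$ is even, $X$ is a flag variety and is covered by Franke, Manin and Tschinkel \cite{FMT}. The geometry becomes richer as $R$ grows, and the extreme case $n=2R$ is of particular interest. For $(n,R)=(6,3)$ we obtain Fano fivefolds of genus $8$ and degree $14$ in Mukai's classification \cite{Mukai}. For $(8,4)$ and $(10,5)$ we obtain the eightfolds and elevenfolds of Segal and Thomas \cite{ST}, whose derived categories contain, in general, that of a quartic K3 surface and of a quintic threefold, respectively.

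It is natural to try the circle method on \eqref{eq:system}, which consists of $R$ quadratic equations in $2n$ variables. The work of Birch \cite{Birch}, and its bihomogeneous version due to Schindler \cite{Schindler}, require $R\ll\sqrt n$. The results of Rydin Myerson \cite{RM} and Hochfilzer \cite[Thm.~1.1]{Hoch} count the solutions in a cube if every non-trivial real combination of the $A_i$ has rank greater than $4R$. This forces $R<n/4$, and \cite{Hoch} needs more variables still when $v$ and $w$ have different sizes. Very recently, Kim and Yeon \cite{KY} have used homogeneous dynamics to handle non-singular systems of $R$ quadratic forms in at least $4R+1$ variables. However, \eqref{eq:system} is singular as soon as $R\geq 2$, and Theorem \ref{t:main} allows exactly $4R$ variables. In the latter case the expected number of solutions of size $P$ has order $P^n$, which is the square root of the number of terms in the exponential sum. The minor arcs then really do contribute as much as the major arcs, on account of the solutions in which $v$ and $w$ are proportional.

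Our proof has two parts. The first is an upper bound for the number of solutions of \eqref{eq:system} that loses no factor $P^\ve$, nor even a logarithm. The exponential sums are governed by a family of self-dual lattices, as in Davenport's shrinking lemma \cite[Lemma~12.6]{Dav} and in \cite{KY}. We estimate the number of short vectors in these lattices in terms of the original counting function at a smaller scale, and win a small constant factor in doing so. Bonolis, Browning and Huang \cite[\S 5]{BBH} control lopsided lattices in a comparable way, by viewing short vectors as points of small height on the threefold under study.

The second part is only needed when $n=2R$. Here we evaluate the minor arcs using Ratner's theorem \cite{Ratner}, through work of Mozes and Shah \cite{MS}. Ratner's theorem has been combined with estimates in the cusp by Eskin, Margulis and Mozes \cite{EMM} and by Marklof \cite{Marklof}, in order to study the values of one irrational quadratic form. In our setting the limiting measure has an extra unipotent invariance, and this shows that the minor arcs only see solutions on a further hyperplane section of $X$. This step is qualitative, and we make no claim about the error term in Theorem \ref{t:main}.

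\section{Roadmap of the proof}\label{s:road}

We begin by describing the set $Z=Z_1\cup Z_2$. The closed set $Z_1$ consists of the planes in $X$ that contain a non-zero point of $D$. Let $\cA$ be the span of $A_1,\dots,A_R$. The definition of $Z_2$ depends on $n-2R$.
\begin{itemize}
\item If $n=2R$, then Lemma \ref{l:even} provides a skew-symmetric integer matrix $A_0\notin\cA$ which is a multiple of $A'A^{-1}A'$, for certain rational $A,A'\in\cA$. We put $\omega_0(v,w)=w\cdot A_0v$ and let $Z_2$ be the section $\omega_0=0$ of $X$.
\item If $n=2R+1$ and $\omega$ vanishes on a subspace $V_0$ of dimension $R+1$, then we call $X$ \emph{special} and put $Z_2=\Gr(2,V_0)$. By Lemma \ref{l:odd} the space $V_0$ is unique, and hence rational.
\item In all other cases $Z_2=\emptyset$.
\end{itemize}
It will follow from Lemma \ref{l:rank} that $Z\neq X$. We fix a non-empty open set $X^\circ\subset X\setminus Z$.

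Let $\cL(P)$ be the set of rank two lattices $L=\ZZ v\oplus\ZZ w\subset\ZZ^n$, not necessarily primitive, such that $\langle v,w\rangle\in X^\circ(\QQ)$ and $\|v\wedge w\|\leq P^2$. We shall count these by means of their reduced bases. The basic quantity is
$$
M(P_1,P_2)=\#\{(v,w)\in\ZZ^{2n}:\omega(v,w)=0,\ v\notin D,\ |v|\leq P_1,\ |w|\leq P_2\},
$$
for which we prove the following bound in Section \ref{s:upper}.

\begin{theorem}\label{t:upper}
For $1\leq P_1\leq P_2$ we have $M(P_1,P_2)\ll(P_1P_2)^s$.
\end{theorem}

When $v$ and $w$ have comparable lengths we need an asymptotic formula. Let
$$
Y=\{(v,w):\omega(v,w)=0,\ v\wedge w\neq 0\}.
$$
This is a $\GL_2$-torsor over $X$, so it is smooth and geometrically integral. For $p\leq\infty$, let $\mu_p$ be the measure on $Y(\QQ_p)$ given by the Leray form $\mathrm{d}v\,\mathrm{d}w/\mathrm{d}\omega_1\cdots\mathrm{d}\omega_R$. Proper subvarieties of $Y$ have measure zero. Write $A(\alpha)=\sum_{i=1}^R\alpha_iA_i$. For $a\in\QQ^R$, let $\iota(a)$ be the index in $\ZZ^n$ of $\{v\in\ZZ^n:A(a)v\in\ZZ^n\}$. The singular series is
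$$
\fS=\sum_{a\in\QQ^R/\ZZ^R}\frac{1}{\iota(a)},
$$
and it converges by Lemma \ref{l:local}. The next result is proved in Section \ref{s:circle}.

\begin{proposition}\label{p:asymp}
Let $\Phi$ be a continuous function of compact support on $Y(\RR)$. Then
$$
\lim_{P\to\infty}P^{-2s}\sum_{\substack{(v,w)\in Y(\QQ)\cap\ZZ^{2n}\\ \langle v,w\rangle\in X^\circ}}\Phi(v/P,w/P)=\fS\int\Phi\dd\mu_\infty.
$$
\end{proposition}

The lattices that escape this result are disposed of by Theorem \ref{t:upper}.

\begin{proposition}\label{p:cusp}
Let $0<\delta<1$. The number of $L\in\cL(P)$ that contain a non-zero vector of length at most $\delta P$ is $O(\delta^2P^{2s})$.
\end{proposition}

\begin{proof}
Let $v,w$ be a reduced basis of $L$ with $T\leq|v|<2T$, where $T\leq\delta P$ is a power of two. Then $|w|\ll P^2/T$, and $v\notin D$ since $X^\circ$ avoids $Z_1$. Each pair $(v,w+mv)$ with $|m|\leq P^2/T^2$ generates $L$ and is counted by $M(2T,CP^2/T)$, for a suitable constant $C\geq 2$. Hence there are $O(T^2P^{2s-2})$ such lattices, and it remains to sum over $T$.
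\end{proof}

Theorem \ref{t:main} is deduced from these two propositions in Section \ref{s:constant}.

\subsection*{Notation}
Implied constants may depend on $A_1,\dots,A_R$, on the norm $\|\cdot\|$ and on $\ve>0$. We write $|\cdot|$ for the Euclidean norm, $\e(t)=\exp(2\pi it)$ and $\TT=\RR/\ZZ$. The symbol $\perp$ refers to the dot product. For a lattice $L$, we let $L^*$ be its dual inside the real span of $L$, and we put $L[r]=\{z\in L:|z|\leq r\}$. For $v\in\ZZ^n$ we put
$$
L_v=\ZZ^n\cap E_v^\perp=\{w\in\ZZ^n:\omega(v,w)=0\}.
$$

\section{Preliminary results}\label{s:prelim}

\subsection{Systems of alternating forms}
In this subsection we work over $\CC$. By the Jacobian criterion, our hypothesis on $X$ says that
\begin{equation}\label{eq:smooth}
\text{if $\alpha\neq0$, then $\ker A(\alpha)$ contains no plane on which $\omega$ vanishes.}
\end{equation}
For $0\leq\rho<R$, put $D_\rho=\{v:\dim E_v=\rho\}$.

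\begin{lemma}\label{l:rank}
The following hold.
\begin{itemize}
\item[(i)] For $j\geq2$, the set $\Sigma_j=\{\alpha\neq0:\dim\ker A(\alpha)=j\}$ has dimension at most $R-2j+3$.
\item[(ii)] For any $k\in\CC^n$, the set $\{(\alpha,v):\alpha\neq 0,\ A(\alpha)v=k\}$ has dimension at most $R+1$.
\item[(iii)] We have $\dim D_\rho\leq\rho+1$ and $\dim D\leq R$. Moreover, $\dim Z_1\leq n-2<\dim X$.
\item[(iv)] If a matrix $A'$ satisfies $A'v\in E_v$ for all $v\notin D$, then $A'\in\cA$. In particular, if $A'\notin\cA$, then $w\cdot A'v$ does not vanish identically on $Y$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\alpha$ be a smooth point of a component $\Sigma$ of $\Sigma_j$, and let $\beta$ be tangent to $\Sigma$ at $\alpha$. The kernels form a vector bundle on $\Sigma$. Differentiating $A(\alpha)v=0$ along a local section gives $A(\beta)v\in\operatorname{im}A(\alpha)=(\ker A(\alpha))^\perp$, for all $v\in\ker A(\alpha)$. Thus the restrictions of the $\omega_i$ to $\ker A(\alpha)$ span a space of dimension at most $R-\dim\Sigma$. By \eqref{eq:smooth} they have no common zero on the Grassmannian of planes in $\ker A(\alpha)$, which has dimension $2j-4$. This proves (i).

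The set in (ii) has fibres of dimension at most $j$ over $\Sigma_j$. Its part over $\Sigma_j$ therefore has dimension at most $R+1$ if $j\leq1$, and at most $R-j+3$ if $j\geq2$. This proves (ii).

When $k=0$, the fibre over $v\in D_\rho$ has dimension $R-\rho$, whence $\dim D_\rho\leq\rho+1$. The planes in $X$ through a non-zero $v\in D_\rho$ form a $\PP^{n-\rho-2}$, so that $\dim Z_1\leq n-2$. Finally, $\dim X=n+s-4\geq n-1$. This proves (iii).

In (iv) we can write $A'v=\sum_ic_i(v)A_iv$, for functions $c_i$ that are regular off $D$ and homogeneous of degree $0$. Since $D$ has codimension at least $3$, they extend to polynomials and so are constant. If $w\cdot A'v$ vanishes on $Y$, then $A'v$ is orthogonal to $E_v^\perp$ for all $v\notin D$, and so $A'\in\cA$.
\end{proof}

\begin{lemma}\label{l:odd}
Let $n=2R+1$. If $V_1,V_2$ are subspaces with $\omega(V_1,V_2)=0$ and $\dim V_1+\dim V_2=n+1$, then $V_1=V_2$. In particular, $\omega$ vanishes on at most one subspace of dimension $R+1$.
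\end{lemma}

\begin{proof}
Suppose that $V_1\neq V_2$. On passing to $V_1\cap V_2$ and $V_1+V_2$, we may assume that $V_1\subset V_2$. Put $d=\dim V_1$. Then $V_2/V_1$ has positive even dimension, and the form induced on it by $\alpha\cdot\omega$ is degenerate for a set of $\alpha$ of dimension at least $R-1\geq1$. For such $\alpha$, the matrix $A(\alpha)$ maps a space of dimension $d+2$ into $V_2^\perp$, which has dimension $d-1$. Hence $\dim\ker A(\alpha)\geq3$, contrary to Lemma \ref{l:rank}(i). For the last part, apply this to the intersection and the sum of two such subspaces.
\end{proof}

\begin{lemma}\label{l:even}
Let $n=2R$, so that $R\geq3$.
\begin{itemize}
\item[(i)] The Pfaffian $f(\alpha)=\Pf A(\alpha)$ is irreducible of degree $R$.
\item[(ii)] If $E$ is a subspace of dimension $\rho$, with $1\leq\rho<R$, then the subspace $\{v:E_v\subset E\}$ has dimension at most $\rho-1$.
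\item[(iii)] No component of the closure of $D_\rho$ is a linear space of dimension $\rho+1$.
\item[(iv)] There are rational $A,A'\in\cA$, with $A$ invertible, such that $A'A^{-1}A'\notin\cA$.
\end{itemize}
\end{lemma}

\begin{proof}
Lemma \ref{l:rank}(i) shows that $f\neq0$. At $\alpha\in\Sigma_2$, with kernel $\langle v,w\rangle$, the gradient of $f$ is a non-zero multiple of $\omega(v,w)$, which is non-zero by \eqref{eq:smooth}. Thus the non-zero singular points of $f=0$ lie in $\bigcup_{j\geq4}\Sigma_j$, which has dimension at most $R-5$. A factorisation of $f$ would produce a singular locus of dimension at least $R-2\geq1$. This proves (i). In particular, $f$ does not vanish on any hypersurface of degree less than $R$.

If the space in (ii) contained a subspace $V_1$ of dimension $\rho$, then $f$ would vanish wherever the determinant of $A(\alpha):V_1\to E$ does. This determinant is a form of degree $\rho<R$, and so (ii) follows.

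Suppose that $V_1$ is a component as in (iii). The pairs $(\alpha,v)$ with $\alpha\neq0$, $0\neq v\in V_1$ and $A(\alpha)v=0$ form a set of dimension at least $R+1$, whose part over $\bigcup_{j\geq4}\Sigma_j$ has dimension at most $R-1$. This set is therefore dense in the bundle of kernels over $\Sigma_2$, which is irreducible of dimension $R+1$. Hence $\ker A(\alpha)\subset V_1$ for all $\alpha\in\Sigma_2$. Now $f(\alpha)A(\alpha)^{-1}$ is a matrix of forms of degree $R-1$, and its columns lie in $\ker A(\alpha)$ when $\alpha\in\Sigma_2$. Since $f$ is irreducible of degree $R$, these columns must lie in $V_1$ for every $\alpha$. This is absurd, because $V_1\neq\CC^n$.

Suppose that (iv) fails and fix an invertible rational $A\in\cA$. By density and polarisation, $A'A^{-1}A''+A''A^{-1}A'\in\cA$ for all $A',A''\in\cA$. By (i) we can choose $A'\in\cA$ such that $\Pf(tA-A')$ has $R$ distinct roots, so that $T=A^{-1}A'$ has $R$ distinct eigenvalues. Induction shows that $AT^j\in\cA$ for all $j\geq0$, whence $A,AT,\dots,AT^{R-1}$ is a basis of $\cA$. But then an eigenvector of $T$ is killed by a hyperplane in $\cA$, which contradicts (i).
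\end{proof}

We will need to understand the large linear spaces in the cone
$$
\cN=\{(v,k)\in\CC^{2n}:\operatorname{rank}(A_1v,\dots,A_Rv,k)\leq R\}.
$$
Note that $(v,k)\notin\cN$ if and only if $v\notin D$ and $k\notin E_v$. We call a subspace of $\CC^{2n}$ \emph{Lagrangian} if it has dimension $n$ and is totally isotropic for the symmetric form
\begin{equation}\label{eq:pairing}
[(v,k),(v',k')]=v\cdot k'+v'\cdot k.
\end{equation}

\begin{lemma}\label{l:lagr}
Let $W\subset\cN$ be a rational Lagrangian subspace whose projection $V_1$ to the first factor has dimension greater than $n/2$. Then either $W=\{(v,-A(a)v):v\in\CC^n\}$ for some $a\in\QQ^R$, or else $X$ is special and $W=V_0\times V_0^\perp$.
\end{lemma}

\begin{proof}
If $V_1=\CC^n$, then $W$ is a graph and we apply Lemma \ref{l:rank}(iv). Suppose that $V_1\neq\CC^n$. Since $W$ is Lagrangian, it contains $0\times V_1^\perp$. Since $\dim V_1>R$, the set $V_1\setminus D$ is dense in $V_1$, and for $v$ in this set we have $V_1^\perp\subset E_v$. Lemma \ref{l:rank}(ii), applied with a non-zero $k\in V_1^\perp$, gives $\dim V_1\leq R+1$. Hence $\dim V_1=R+1$ and $n\in\{2R,2R+1\}$.

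If $n=2R+1$, then $E_v=V_1^\perp$ for $v\in V_1\setminus D$. Thus $\omega$ vanishes on $V_1$ and $W=V_1\times V_1^\perp$, as required.

If $n=2R$, then $\dim V_1^\perp=R-1$. The maps $\alpha\mapsto A(\alpha)v \bmod V_1^\perp$, for $v\in V_1$, form a vector space of linear maps of rank at most one. In any such space, either all the maps vanish on one hyperplane or all their images lie in one line. In both cases there is a hyperplane of $\alpha$ for which $\dim A(\alpha)V_1\leq R$. The Pfaffian vanishes on this hyperplane, contrary to Lemma \ref{l:even}(i).
\end{proof}

\subsection{Geometry of numbers}
Let $L$ be a lattice of rank $m\leq2n$, with successive minima $\lambda_1\leq\dots\leq\lambda_m$. We recall the standard estimates
\begin{equation}\label{eq:minima}
\#L[r]\asymp\prod_{i=1}^m\Big(1+\frac r{\lambda_i}\Big),\qquad \det L\asymp\prod_{i=1}^m\lambda_i,\qquad \lambda_i(L)\lambda_{m+1-i}(L^*)\asymp1,
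\end{equation}
which come from the theorems of Minkowski and Mahler \cite[Ch.~VIII]{Cassels}.

\begin{lemma}\label{l:lattice}
Let $0<r\leq r'$.
\begin{itemize}
\item[(i)] We have $\#L[r']\ll(r'/r)^j\#L[r]$ if $j=m$, or if $\lambda_{j+1}\gg r'$.
\item[(ii)] We have $\#L[r]-1\ll(r/r')\#L[r']$.
\item[(iii)] We have $\#L^*[1/r]\asymp r^{-m}\det L\cdot\#L[r]$.
\item[(iv)] We have $\sum_{z\in L}(1+|z|/r)^{-m-1}\ll\#L[r]$.
\item[(v)] If $L\subset\ZZ^n$ and $r\geq1$, then $\#L[r]\ll r^m/\min(\det L,r)$.
\end{itemize}
\end{lemma}

\begin{proof}
Parts (i) and (iii) are immediate from \eqref{eq:minima}. In (ii) we may assume that $\lambda_1\leq r$, and then $1+r/\lambda_1\leq2(r/r')(1+r'/\lambda_1)$. Part (iv) follows from (i) by dyadic summation. For (v), note that all $\lambda_i\geq1$, so that $\prod_i\min(\lambda_i,r)\geq\min(\prod_i\lambda_i,r)$.
\end{proof}

\subsection{Local densities}
Right multiplication by $g\in\GL_2$ multiplies the Leray form on $Y$ by $(\det g)^s$. Hence, if $y=(v,w)$ is a local section of $Y\to X$, then in the coordinates $y(x)g$ this form is $(\det g)^{s-2}\,\mathrm{d}g\wedge\xi$. Here $\mathrm{d}g$ is the additive volume form on $2\times2$ matrices and $\xi$ is a local volume form on $X$. The assignment $(v\wedge w)^{\otimes s}\mapsto\xi$ is independent of $y$ and defines an isomorphism $\mathcal{O}(-s)\cong K_X$ over $\QQ$.

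Let $\|\cdot\|_p$ be the $p$-adic maximum norm, and put $\|\cdot\|_\infty=\|\cdot\|$. Peyre's local measure on $X(\QQ_p)$, for our height, is then $\mathrm{d}\tau_p=|\xi|_p/\|v\wedge w\|_p^s$. It follows that
\begin{equation}\label{eq:fibre}
\int_{Y(\QQ_p)}\Phi\dd\mu_p=\int_{X(\QQ_p)}\int_{\GL_2(\QQ_p)}\Phi(y(x)g)|\det g|_p^{s-2}\dd g\dd\tau_p(x),
\end{equation}
where now $y(x)=(v,w)$ is any basis of $x$ with $\|v\wedge w\|_p=1$. We also write $\tau_p$ for the total mass of $X(\QQ_p)$. The product $\prod_{p<\infty}(1-p^{-1})\tau_p$ converges absolutely, by \cite[\S 2.2]{Peyre}.

Put $\Phi_0(v,w)=\exp(-\pi|v|^2-\pi|w|^2)$ and
\begin{equation}\label{eq:I}
I(\beta)=\int_{\RR^n}\exp\big(-\pi|v|^2-\pi|A(\beta)v|^2\big)\dd v=\det\big(1+A(\beta)^TA(\beta)\big)^{-1/2}.
\end{equation}

\begin{lemma}\label{l:local}
We have $\int_{\RR^R}I(\beta)\dd\beta=\int\Phi_0\dd\mu_\infty<\infty$ and
$$
\fS=\frac{\zeta(s)\zeta(s-1)}{\zeta(2)}\prod_{p<\infty}\Big(1-\frac1p\Big)\tau_p<\infty.
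$$
\end{lemma}

\begin{proof}
All the terms below are non-negative, so we may rearrange freely. For $v\notin D$, let $\Delta_p(v)$ be the norm of $A_1v\wedge\dots\wedge A_Rv$, where we use the Euclidean norm if $p=\infty$ and the maximum norm otherwise. Integrating first over $\beta$ gives
$$
\int_{\RR^R} I(\beta)\dd\beta=\int_{\RR^n}\frac{\exp(-\pi|v|^2)}{\Delta_\infty(v)}\dd v.
$$
We get the same expression for $\int\Phi_0\dd\mu_\infty$ by integrating first over $w\in E_v^\perp$. It is finite by \eqref{eq:fibre}, since $X(\RR)$ is compact.

The Chinese remainder theorem gives $\fS=\prod_p\sigma_p$, where
$$
\sigma_p=\int_{\QQ_p^R}\vol\{v\in\ZZ_p^n:A(\alpha)v\in\ZZ_p^n\}\dd\alpha=\int_{\ZZ_p^n}\frac{\mathrm{d}v}{\Delta_p(v)}=\mu_p\big(Y(\QQ_p)\cap\ZZ_p^{2n}\big).
$$
The last two equalities follow on putting the matrix $(A_1v,\dots,A_Rv)$ into Smith normal form. By \eqref{eq:fibre},
$$
\sigma_p=\tau_p\int_{\mathrm{M}_2(\ZZ_p)}|\det g|_p^{s-2}\dd g=\frac{(1-p^{-1})(1-p^{-2})}{(1-p^{-s})(1-p^{1-s})}\,\tau_p.
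$$
Since $s\geq3$, this completes the proof.
\end{proof}

\section{Upper bounds for $M(P_1,P_2)$ and related sums}\label{s:upper}

The aim of this section is to prove Theorem \ref{t:upper}, together with a more precise estimate that will control the minor arcs. For $P\geq1$, put
$$
K(P)=\sup_{1\leq T\leq P}T^{-2s}M(T,T),
$$
which is finite and non-decreasing. The lattice $L_v$ has rank $s$ when $v\notin D$. Hence Lemma \ref{l:lattice}(i) yields
\begin{equation}\label{eq:lopsided}
M(P_1,P_2)\ll K(P)(P_1P_2)^s\qquad(0<P_1\leq\min(P,P_2)),
\end{equation}
the left hand side being zero if $P_1<1$. Our task is to show that $K(P)\ll1$.

\subsection{Degenerate vectors}
Salberger \cite[Thm.~0.1]{Salberger} has shown that an integral projective variety over $\QQ$, of dimension $d\geq 1$ and degree at least $2$, has $O(P^{d+\ve})$ rational points of height at most $P$. On summing over multiples, the same bound holds for the integer points of length at most $P$ on its affine cone. Put $\eta=1/(2n)$.

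\begin{lemma}\label{l:degen}
For $P\geq1$ we have
$$
\sum_{\substack{v\in D\cap\ZZ^n\\0<|v|\leq P}}\#L_v[P]\ll P^{2s-\eta}.
$$
\end{lemma}

\begin{proof}
The cone $\{(v,w):v\in D,\ \omega(v,w)=0\}$ has dimension at most $n+1$, by Lemma \ref{l:rank}(iii). The sum is therefore $O(P^{n+1})$, which suffices when $n\geq2R+2$.

Let $n=2R+1$, so that $2s=n+1$. The components of our cone are invariant under scaling $v$ and $w$ separately. A linear component of dimension $n+1$ would thus take the shape $V_1\times V_2$, with $V_1\subset D$. Lemma \ref{l:odd} would then give $\dim V_1=R+1$, which is impossible. Hence the sum is $O(P^{n+\ve})$, by Salberger's bound.

Finally, let $n=2R$, so that $2s=n$ and $D_0=\{0\}$. Fix $1\leq\rho<R$ and put $T=P^{1/(n+1)}$. For $v\in D_\rho$, the primitive lattice $L_v$ has rank $n-\rho$. There are $O(T^n)$ primitive lattices of this rank with determinant at most $T$, by \cite{Schmidt}, and each arises from $O(P^{\rho-1})$ vectors $v$, by Lemma \ref{l:even}(ii). Moreover, $D_\rho$ has $O(P^{\rho+\ve})$ integer points of length at most $P$, by Lemma \ref{l:even}(iii) and Salberger's bound. Lemma \ref{l:lattice}(v) now shows that $D_\rho$ contributes
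$$
\ll T^nP^{\rho-1}\cdot P^{n-\rho}+P^{\rho+\ve}\cdot P^{n-\rho}T^{-1}\ll P^{n-\eta},
$$
if $\ve$ is small enough.
\end{proof}

\subsection{A family of self-dual lattices}
For $P\geq1$ and an $n\times n$ matrix $A$, define $a_P,u(A)\in\SL_{2n}(\RR)$ by
$$
a_P(v,k)=(v/P,Pk),\qquad u(A)(v,k)=(v,k+Av).
$$
For $\alpha\in\TT^R$ we put $\Lambda_{\alpha,P}=a_Pu(A(\alpha))\ZZ^{2n}$, and we label the points of this lattice by the corresponding $(v,k)\in\ZZ^{2n}$. Both $a_P$ and $u(A(\alpha))$ preserve $\cN$ and the form \eqref{eq:pairing}, which is unimodular on $\ZZ^{2n}$. Hence $\Lambda_{\alpha,P}^*$ is obtained from $\Lambda_{\alpha,P}$ by swapping the two factors. By \eqref{eq:minima}, the successive minima of $\Lambda_{\alpha,P}$ satisfy
\begin{equation}\label{eq:selfdual}
\lambda_n\lambda_{n+1}\asymp1,\qquad\lambda_{n+1}\gg1.
\end{equation}

For a Schwartz function $\Phi$ on $\RR^{2n}$, put
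$$
S_\Phi(\alpha)=\sum_{v,w\in\ZZ^n}\Phi(v/P,w/P)\e(\alpha\cdot\omega(v,w)).
$$
Poisson summation in $w$ gives
\begin{equation}\label{eq:poisson}
S_\Phi(\alpha)=P^nF_\Phi(\Lambda_{\alpha,P}),\qquad F_\Phi(\Lambda)=\sum_{(x,y)\in\Lambda}\int_{\RR^n}\Phi(x,z)\e(y\cdot z)\dd z.
\end{equation}
For the Gaussian $\Phi_0$, the function $F_{\Phi_0}$ is $\Theta(\Lambda)=\sum_{z\in\Lambda}\exp(-\pi|z|^2)$. Lemma \ref{l:lattice}(iv) shows that $\Theta(\Lambda)\asymp\#\Lambda[1]$, and that $|F_\Phi|$ is at most $\Theta$ times a fixed Schwartz seminorm of $\Phi$. We next estimate the average number of short vectors.

\begin{lemma}\label{l:mean}
For $0<r\leq1$ and $P\geq1$ we have
\begin{align}
\int_{\TT^R}\big(\#\Lambda_{\alpha,P}[r]-1\big)\dd\alpha&\ll\big(r^nK(P)+P^{-\eta}\big)P^{n-2R},\label{eq:mean1}\\
\int_{\TT^R}\#\big(\Lambda_{\alpha,P}[r]\setminus\cN\big)\dd\alpha&\ll r^{n+2}K(P)P^{n-2R}.\label{eq:mean2}
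\end{align}
\end{lemma}

\begin{proof}
Put $\delta=r/P$. The points being counted satisfy $|v|\leq rP$ and $|k+A(\alpha)v|\leq\delta$. There are no non-zero points with $v=0$ unless $r=P=1$, in which case the lemma is trivial.

For fixed $v$, we majorise by a Gaussian and apply Poisson summation and Lemma \ref{l:lattice}(iv). This gives
$$
\int_{\TT^R}\#\{k:|k+A(\alpha)v|\leq\delta\}\dd\alpha\ll\delta^n\sum_{w\in L_v}\exp(-\pi\delta^2|w|^2)\ll\delta^n\#L_v[1/\delta].
$$
By \eqref{eq:lopsided}, the vectors $v\notin D$ contribute $\ll\delta^nM(rP,P/r)\ll r^nK(P)P^{2s-n}$ to \eqref{eq:mean1}. For $v\in D$ we increase $r$ to $1$ and use Lemma \ref{l:degen}. Since $2s-n=n-2R$, this proves \eqref{eq:mean1}.

In \eqref{eq:mean2} we have $v\notin D$ and $k\notin E_v$. Fix $v$ and let $\Gamma_v\subset E_v$ be the lattice with basis $A_1v,\dots,A_Rv$. Unfolding the integral, we find that $v$ contributes at most
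$$
\sum_{\substack{k\in\ZZ^n/\Gamma_v\\k\notin E_v}}\vol\{\alpha\in\RR^R:|k+A(\alpha)v|\leq\delta\}\ll\frac{\delta^R}{\det\Gamma_v}\#\{k\in\ZZ^n/\Gamma_v:0<\operatorname{dist}(k,E_v)\leq\delta\}.
$$
Orthogonal projection along $E_v$ maps $\ZZ^n/\Gamma_v$ onto $L_v^*$. The kernel has order $\det\Gamma_v/\det L_v$, because $\det(\ZZ^n\cap E_v)=\det L_v$. By parts (ii) and (iii) of Lemma \ref{l:lattice}, the contribution from $v$ is therefore
$$
\ll\frac{\delta^R}{\det L_v}\big(\#L_v^*[\delta]-1\big)\ll\frac{\delta^Rr^2}{\det L_v}\,\#L_v^*[1/(rP)]\ll\delta^Rr^2(rP)^{-s}\#L_v[rP].
$$
The sum over $v$ is $\ll\delta^Rr^2(rP)^sK(P)$, which is \eqref{eq:mean2}.
\end{proof}

The extra factor $r^2$ in \eqref{eq:mean2} is the saving on which our argument rests. We can now split up $\Theta_P(\alpha)=\Theta(\Lambda_{\alpha,P})$. Put
$$
h_P(\alpha)=P^n\sum_{a\in\QQ^R}\frac{I(P^2(\alpha-a))}{\iota(a)}.
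$$
If $X$ is special, let $\kappa=1$ and let $\Theta'_P(\alpha)$ be the sum $\Theta_P(\alpha)$ with the terms $v\in V_0$ omitted. Otherwise let $\kappa=0$ and $\Theta_P'=\Theta_P$.

\begin{proposition}\label{p:split}
Let $\sigma>0$ be sufficiently small and let $P\geq1$. There is a function $g=g_{\sigma,P}\geq0$ on $\TT^R$ such that
$$
\Theta_P\ll\sigma^{-2n}+g+h_P+\kappa P,\qquad\Theta_P'\ll\sigma^{-2n}+g+h_P+\kappa\sigma P,
$$
and
$$
\int_{\TT^R}g(\alpha)\dd\alpha\ll\big(\sigma K(P)+\sigma^{-2n}P^{-\eta}\big)P^{n-2R}.
$$
The implied constants are independent of $\sigma$.
\end{proposition}

\begin{proof}
Write $\Lambda=\Lambda_{\alpha,P}$ and $C=1+n(R+1)$, and assume that $\sigma\leq1/C$. We take
$$
g(\alpha)=\sigma^{1-2n}\big(\#\Lambda[\sigma^2]-1\big)+\sigma^{-n}\#\big(\Lambda[C\sigma]\setminus\cN\big).
$$
The bound for its integral follows from Lemma \ref{l:mean}.

Let $W$ be the span of $\Lambda[\sigma]$. The form \eqref{eq:pairing} takes integer values on $\Lambda$, and these are at most $\sigma^2<1$ in modulus on $\Lambda[\sigma]$. Thus $W$ is totally isotropic and $\dim W\leq n$. By \eqref{eq:selfdual} and Lemma \ref{l:lattice}(i),
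\begin{equation}\label{eq:shrink}
\Theta_P'(\alpha)\leq\Theta_P(\alpha)\ll\sigma^{-n}\#\Lambda[\sigma].
\end{equation}

\emph{Case 1: $\dim W<n$.} Then $\lambda_n>\sigma$, and Lemma \ref{l:lattice}(i) gives $\#\Lambda[\sigma]\ll\sigma^{1-n}\#\Lambda[\sigma^2]$. Hence $\Theta_P(\alpha)\ll\sigma^{-2n}+g(\alpha)$.

\emph{Case 2: $W\not\subset\cN$.} Some form $\varphi$ of degree $R+1$ vanishes on $\cN$ but not on $W$. Let $z_1,\dots,z_j\in\Lambda[\sigma]$ be a basis of $W$. For each $z\in\Lambda[\sigma]$, the polynomial $\varphi(z+\sum_ic_iz_i)$ in $c_1,\dots,c_j$ is non-zero, so it is non-zero at some point of $\{0,\dots,R+1\}^j$. This gives a map $\Lambda[\sigma]\to\Lambda[C\sigma]\setminus\cN$ whose fibres have size $O(1)$. Hence $\Theta_P(\alpha)\ll g(\alpha)$, by \eqref{eq:shrink}.

\emph{Case 3: $\dim W=n$ and $W\subset\cN$.} Put $d=\det(\Lambda\cap W)$. Then $d\leq\lambda_1\cdots\lambda_n<1$, and $\Theta_P(\alpha)\ll1/d$ by \eqref{eq:minima} and \eqref{eq:selfdual}. Write $W=a_Pu(A(\alpha))W_0$, so that $W_0\subset\cN$ is a rational Lagrangian subspace. Let $m$ be the dimension of its projection to the first factor. The lattice $\Lambda\cap W$ projects onto a rank $m$ sublattice of $P^{-1}\ZZ^n$, and the kernel is a rank $n-m$ sublattice of $0\times P\ZZ^n$. Therefore $d\geq P^{n-2m}$. It follows that $m>n/2$, so that Lemma \ref{l:lagr} applies to $W_0$.

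If $W_0$ is the graph of $-A(a)$, then $\Lambda\cap W$ is the image of a lattice of index $\iota(a)$ in $\ZZ^n$ under $v\mapsto P^{-1}(v,A(\beta)v)$, where $\beta=P^2(\alpha-a)$. By \eqref{eq:I}, we then have $1/d=P^nI(\beta)/\iota(a)\leq h_P(\alpha)$.

Otherwise $X$ is special and $W=V_0\times V_0^\perp$. Then $m=R+1$, whence $\Theta_P(\alpha)\ll P$. The points with $v\notin V_0$ lie outside $W$, so they have length at least $\lambda_{n+1}$, which is $\gg1/\sigma$ by \eqref{eq:selfdual}. Lemma \ref{l:lattice}(iv) now gives
$$
\Theta_P'(\alpha)\ll\sigma\sum_{z\in\Lambda}|z|\exp(-\pi|z|^2)\ll\sigma\Theta_P(\alpha)\ll\sigma P.
$$
This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:upper}]
Lemma \ref{l:local} shows that
\begin{equation}\label{eq:h}
\int_{\TT^R}h_P(\alpha)\dd\alpha=P^{n-2R}\,\fS\int_{\RR^R}I(\beta)\dd\beta\ll P^{n-2R}.
\end{equation}
Moreover, $\kappa P\leq P^{n-2R}$. By \eqref{eq:poisson} and Proposition \ref{p:split}, we deduce that
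$$
P^{-2s}M(P,P)\ll P^{2R-n}\int_{\TT^R}\Theta_P(\alpha)\dd\alpha\ll\sigma K(P)+\sigma^{-2n},
$$
for all $P\geq1$. Since $K$ is non-decreasing, it follows that $K(P)\ll\sigma K(P)+\sigma^{-2n}$. Taking $\sigma$ to be a small enough constant, we conclude that $K(P)\ll1$. The theorem now follows from \eqref{eq:lopsided}.
\end{proof}

We record for later use that the proof also gives
\begin{equation}\label{eq:theta}
\int_{\TT^R}\Theta_P(\alpha)\dd\alpha\ll P^{n-2R}.
\end{equation}

\section{Asymptotics via the circle method and unipotent flows}\label{s:circle}

In this section we prove Proposition \ref{p:asymp}. Let $\mathcal{S}$ be the set of $(v,w)\in Y(\QQ)\cap\ZZ^{2n}$, subject to $v\notin V_0$ if $X$ is special and to $\omega_0(v,w)\neq0$ if $n=2R$. Define a measure $\nu_P$ on $Y(\RR)$ by
$$
\nu_P(\Phi)=P^{-2s}\sum_{(v,w)\in\mathcal{S}}\Phi(v/P,w/P).
$$
Let $\Omega\subset\RR^{2n}$ be the open set on which $v\wedge w\neq0$ and $\omega$ is a submersion. Then $Y(\RR)$ is a closed submanifold of $\Omega$. We shall prove that
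\begin{equation}\label{eq:goal}
\lim_{P\to\infty}\nu_P(\Phi)=\fS\int\Phi\dd\mu_\infty\qquad(\Phi\in C_c^\infty(\Omega)).
\end{equation}
By approximation, the same then holds for all continuous functions of compact support on $Y(\RR)$.

This suffices for Proposition \ref{p:asymp}. Indeed, if $X$ is special and $v\in V_0\setminus D$, then $E_v^\perp=V_0$. Hence, in every case, $\mathcal{S}$ contains all the pairs counted in the proposition. The remaining pairs in $\mathcal{S}$ lie over $X\setminus X^\circ$. They belong to a closed set of measure zero that is invariant under scaling, and so they make no contribution in the limit.

\subsection{The major arcs}
Let $Q\geq1$ be fixed as $P\to\infty$. Let $\fM$ be the set of $\alpha\in\TT^R$ such that $|\alpha-a|\leq Q/P^2$, for some $a\in\QQ^R$ with denominator at most $Q$, and let $\fm=\TT^R\setminus\fM$. Breaking into residue classes, we obtain
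$$
S_\Phi(a+\beta/P^2)=P^{2n}\Big(\frac{I_\Phi(\beta)}{\iota(a)}+o(1)\Big),\qquad I_\Phi(\beta)=\int_{\RR^{2n}}\Phi(v,w)\e(\beta\cdot\omega(v,w))\dd v\dd w,
$$
uniformly for $|\beta|\leq Q$. If $\Phi\in C_c^\infty(\Omega)$, then the push-forward of $\Phi\dd v\dd w$ under $\omega$ has a smooth density of compact support. Hence $I_\Phi$ is integrable, with integral $\int\Phi\dd\mu_\infty$. The same conclusion holds for $\Phi_0$, by Lemma \ref{l:local}, since $I_{\Phi_0}=I$. For all these weights we therefore have
\begin{equation}\label{eq:major}
\lim_{Q\to\infty}\lim_{P\to\infty}P^{-2s}\int_{\fM}S_\Phi(\alpha)\dd\alpha=\fS\int\Phi\dd\mu_\infty.
\end{equation}

If $\alpha\in\fm$, then in each term of $h_P(\alpha)$ either $a$ has denominator greater than $Q$, or $P^2|\alpha-a|>Q$. The convergence in \eqref{eq:h} shows that $\int_{\fm}h_P\leq\theta(Q)P^{n-2R}$, where $\theta(Q)\to0$ as $Q\to\infty$. Since $K(P)\ll1$, Proposition \ref{p:split} yields
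\begin{equation}\label{eq:tail}
\limsup_{P\to\infty}P^{2R-n}\int_{\fm}(g_{\sigma,P}+h_P)\dd\alpha\ll\sigma+\theta(Q).
\end{equation}

\subsection{The case $n>2R$}
Let $\Phi\in C_c^\infty(\Omega)$. Let $S'_\Phi$ be the sum $S_\Phi$, with the terms $v\in V_0$ omitted if $X$ is special. Then $\nu_P(\Phi)=P^{-2s}\int_{\TT^R}S_\Phi'$. We have $S_\Phi'=S_\Phi+O_\Phi(P^{2n-1})$, so that \eqref{eq:major} also holds for $S'_\Phi$. Moreover, Poisson summation and the proof of Proposition \ref{p:split} give
$$
P^{-n}|S_\Phi'|\ll_\Phi\sigma^{-2n}+g_{\sigma,P}+h_P+\kappa\sigma P.
$$
Indeed, the left hand side is always $O_\Phi(\Theta_P)$, and the last step in Case 3 only used the rapid decay of the Gaussian. Since $n>2R$, it follows from \eqref{eq:tail} that
$$
\limsup_{P\to\infty}P^{-2s}\int_{\fm}|S'_\Phi(\alpha)|\dd\alpha\ll_\Phi\sigma+\theta(Q).
$$
We obtain \eqref{eq:goal} on letting $\sigma\to0$ and $Q\to\infty$.

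\subsection{The case $n=2R$: equidistribution}
For the rest of this section $n=2R$, so that $2s=n$. Let $G=\SL_{2n}(\RR)$ and $\Gamma=\SL_{2n}(\ZZ)$, and identify $G/\Gamma$ with the space of unimodular lattices. We use the following form of a theorem of Mozes and Shah \cite[Thm.~1.1]{MS}. The last assertion is due to Shah \cite[Prop.~3.2]{Shah}.

\begin{lemma}[Mozes--Shah]\label{l:MS}
Let $m_i$ be the invariant probability measures on a sequence of compact orbits of a connected abelian unipotent subgroup of $G$. Suppose that they converge weakly to a probability measure $m'$ on $G/\Gamma$. Then there exist $g\in G$, a closed connected subgroup $J\subset G$ and a sequence $g_i\to1$ such that $m'$ is the $gJg^{-1}$-invariant probability measure on the closed set $gJ\Gamma/\Gamma$, and $\operatorname{supp}m_i\subset g_igJ\Gamma/\Gamma$ for all large $i$. Moreover, $\Lie J$ is defined over $\QQ$.
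\end{lemma}

Here each $m_i$ is the Haar measure on a torus, so it is ergodic for some unipotent one-parameter subgroup, as required in \cite{MS}.

For each invertible rational $A\in\cA$, let $H_A\cong\SL_2$ be the $\QQ$-group of matrices
$$
\begin{pmatrix}a&bA^{-1}\\cA&d\end{pmatrix}\qquad(ad-bc=1).
$$
It contains $a_P$ and $u(tA)$. Together these groups generate a connected $\QQ$-group with no non-trivial characters. Let $H$ be the identity component of its real points, so that $\Lie H$ is generated by the algebras $\Lie H_A$. By the theorem of Borel and Harish-Chandra, $H\Gamma/\Gamma$ is closed and carries an $H$-invariant probability measure $m$.

The invertible rational matrices span $\cA$, so $H$ contains $u(A(\alpha))$ for all $\alpha\in\RR^R$. If $x=\left(\begin{smallmatrix}0&0\\A'&0\end{smallmatrix}\right)$ and $y=\left(\begin{smallmatrix}0&A^{-1}\\0&0\end{smallmatrix}\right)$, then the Lie bracket $[[x,y],x]$ equals $\left(\begin{smallmatrix}0&0\\2A'A^{-1}A'&0\end{smallmatrix}\right)$. Hence $H$ also contains $u(tA_0)$ for all $t\in\RR$.

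Let $m_P$ and $m_P^+$ be the images in $G/\Gamma$ of the Haar measures on $\TT^R$ and $\TT^{R+1}$ under
$$
\alpha\mapsto\Lambda_{\alpha,P}\qquad\text{and}\qquad(\alpha,t)\mapsto a_Pu(A(\alpha)+tA_0)\ZZ^{2n},
$$
respectively. Both are supported on $H\Gamma/\Gamma$. Applying \eqref{eq:poisson} with and without the extra equation $\omega_0=0$, we find that
\begin{equation}\label{eq:difference}
\nu_P(\Phi_0)=\int\Theta\dd m_P-\int\Theta\dd m_P^+.
\end{equation}
The next result is closely related to work of Shah and Weiss \cite{SW}.

\begin{lemma}\label{l:equi}
Both $m_P$ and $m_P^+$ converge weakly to $m$, as $P\to\infty$. Moreover, $\int\Theta\dd m<\infty$.
\end{lemma}

\begin{proof}
By \eqref{eq:difference} and \eqref{eq:theta} we have $\int\Theta\dd m_P^+\leq\int\Theta\dd m_P\ll1$. The sets $\{\Theta\leq T\}$ are compact, by Mahler's criterion, so both families are tight. It is enough to show that $m'=m$, for any limit $m'$ of either family along a sequence $P_i\to\infty$. The last assertion then follows from Fatou's lemma.

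Let $U$ be the group of all $u(A(\alpha))$, or of all $u(A(\alpha)+tA_0)$, as appropriate. It is normalised by $a_P$. Lemma \ref{l:MS} gives $a_{P_i}U\subset g_igJ\Gamma$ for large $i$. Since $\Gamma$ is countable, there exists $\gamma_i\in\Gamma$ such that $a_{P_i}u\in g_igJ\gamma_i$ for a set of $u\in U$ of positive measure. This set is a coset of the closed subgroup $U\cap J_i$, where $J_i=\gamma_i^{-1}J\gamma_i$. Therefore $U\subset J_i$ and $a_{P_i}\in g_igJ\gamma_i$.

Let $d=\dim J$ and let $G$ act on $\bigwedge^d\mathrm{M}_{2n}(\RR)$ by conjugation. Choose a non-zero integral vector $q$ spanning $\bigwedge^d\Lie J$. The connected group $J$ contains a lattice, so it is unimodular and fixes $q$. Thus $q_i=\gamma_i^{-1}q$ is an integral vector fixed by $U$, and $a_{P_i}q_i=g_igq$ is bounded.

Let $A\in\cA$ be invertible and rational. The vector $q_i$ is fixed by $u(tA)$ for all $t$, and $a_Pu(tA)a_P^{-1}=u(P^2tA)$. By the representation theory of $H_A\cong\SL_2$, it is therefore a sum of highest weight vectors, on which $a_P$ acts by non-negative powers of $P$. As $a_P$ is diagonal in the standard basis, it follows that $|q_i|\leq|a_{P_i}q_i|\ll1$. On passing to a subsequence we may assume that $q_i$ is constant. The boundedness of $a_{P_i}q_i$ then forces $q_i$ to have weight zero, so that it is fixed by $H_A$.

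Hence $H_A$ normalises $\Lie J_i$. The intersection $\Lie J_i\cap\Lie H_A$ is thus an ideal of the simple algebra $\Lie H_A$, and it is non-zero because $U\subset J_i$. This shows that $\Lie H_A\subset\Lie J_i$ for every $A$, whence $\dim J\geq\dim H$. On the other hand, $gJ\Gamma/\Gamma\subset H\Gamma/\Gamma$, so that $gJg^{-1}\subset H$. We conclude that $gJg^{-1}=H$ and $m'=m$.
\end{proof}

\subsection{The case $n=2R$: final step}
Since $\Theta$ is integrable, the formula
$$
\cD(\Phi)=\int F_\Phi\dd m
$$
defines a tempered distribution on $\RR^{2n}$. We first check that it describes the minor arcs.

\begin{lemma}\label{l:total}
If $\Phi\in C_c^\infty(\Omega)$ or $\Phi=\Phi_0$, then
$$
\lim_{P\to\infty}\int F_\Phi\dd m_P=\fS\int\Phi\dd\mu_\infty+\cD(\Phi).
$$
\end{lemma}

\begin{proof}
Proposition \ref{p:split} gives $\Theta_P\leq C(\sigma^{-2n}+g_{\sigma,P}+h_P)$, for some constant $C$. Let $\chi:G/\Gamma\to[0,1]$ be a continuous function of compact support that equals $1$ when $\Theta\leq2C\sigma^{-2n}$. Then
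$$
(1-\chi(\Lambda_{\alpha,P}))\Theta_P(\alpha)\leq2C\big(g_{\sigma,P}(\alpha)+h_P(\alpha)\big).
$$
The measure of $\fM$ tends to zero as $P\to\infty$. Hence Lemma \ref{l:equi} shows that the integral of $(\chi F_\Phi)(\Lambda_{\alpha,P})$ over $\fm$ tends to $\int\chi F_\Phi\dd m$. Combining this with \eqref{eq:tail}, we obtain
$$
\limsup_{P\to\infty}\Big|\int_{\fm}F_\Phi(\Lambda_{\alpha,P})\dd\alpha-\cD(\Phi)\Big|\ll_\Phi\sigma+\theta(Q)+\int_{\Theta>2C\sigma^{-2n}}\Theta\dd m.
$$
We let $\sigma\to0$ and $Q\to\infty$, and add the contribution \eqref{eq:major} from the major arcs.
\end{proof}

It is clear from \eqref{eq:poisson} that $F_\Phi(u(tA_0)\Lambda)=F_{\e(t\omega_0)\Phi}(\Lambda)$. As $m$ is invariant under $u(tA_0)$, we have $\cD(\e(t\omega_0)\Phi)=\cD(\Phi)$ for all $t$. Differentiating at $t=0$ gives $\cD(\omega_0\Phi)=0$, for every Schwartz function $\Phi$.

Put $\Omega_0=\Omega\cap\{\omega_0\neq0\}$ and let $\Phi\in C_c^\infty(\Omega_0)$. Then $\Phi/\omega_0$ is a Schwartz function, so that $\cD(\Phi)=0$. Moreover, $\nu_P(\Phi)=\int F_\Phi\dd m_P$. Thus Lemma \ref{l:total} proves \eqref{eq:goal} for such $\Phi$.

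It remains to show that the measures $\nu_P$ do not concentrate near $\omega_0=0$. By Lemma \ref{l:equi} and the positivity of $\Theta$,
$$
\liminf_{P\to\infty}\int\Theta\dd m_P^+\geq\int\Theta\dd m=\cD(\Phi_0).
$$
We insert this in \eqref{eq:difference} and apply Lemma \ref{l:total} with $\Phi=\Phi_0$. The term $\cD(\Phi_0)$ cancels, leaving
\begin{equation}\label{eq:noconc}
\limsup_{P\to\infty}\nu_P(\Phi_0)\leq\fS\int\Phi_0\dd\mu_\infty.
\end{equation}
The set $\omega_0=0$ has measure zero in $Y(\RR)$, by Lemma \ref{l:rank}(iv). Given $\delta>0$, we may therefore choose $\psi\in C_c^\infty(\Omega_0)$ with $0\leq\psi\leq1$ and $\int(1-\psi)\Phi_0\dd\mu_\infty<\delta$. Since \eqref{eq:goal} holds for $\psi\Phi_0$, it follows from \eqref{eq:noconc} that $\limsup\nu_P((1-\psi)\Phi_0)\leq\fS\delta$. For any $\Phi\in C_c^\infty(\Omega)$ we have $|(1-\psi)\Phi|\ll_\Phi(1-\psi)\Phi_0$, while \eqref{eq:goal} holds for $\psi\Phi$. Letting $\delta\to0$, we obtain \eqref{eq:goal} in general. This completes the proof of Proposition \ref{p:asymp}.

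\section{Comparison with Peyre's constant}\label{s:constant}

We are ready to prove Theorem \ref{t:main}. Let
$$
\mathcal{F}=\{(v,w)\in Y(\RR):|v|\leq|w|,\ 2|v\cdot w|\leq|v|^2,\ \|v\wedge w\|\leq1\}.
$$
We compute its measure from \eqref{eq:fibre}, taking $y(x)$ to consist of two orthogonal vectors of equal length. Identify the columns of $g$ with complex numbers $\xi$ and $z\xi$. Then $\mathrm{d}g=|\xi|^2\,\mathrm{d}^2\xi\,\mathrm{d}^2z$ and $|\det g|=|\xi|^2|\operatorname{Im}z|$. The variable $z$ runs over the usual fundamental domain for $\SL_2(\ZZ)$ and its complex conjugate. Integrating first over $\xi$, we get
$$
\mu_\infty(\mathcal{F})=\tau_\infty\cdot\frac\pi s\int\frac{\mathrm{d}^2z}{(\operatorname{Im}z)^2}=\tau_\infty\cdot\frac{2\pi^2}{3s}=\frac{4\zeta(2)\tau_\infty}{s}.
$$
For $\delta>0$, the set $\mathcal{F}\cap\{|v|\geq\delta\}$ is compact in $Y(\RR)$, and the same formula shows that its boundary has measure zero.

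Every lattice in $\cL(P)$ has $O(1)$ reduced bases, and these lie in $P\mathcal{F}$. It has exactly four, namely $(\pm v,\pm w)$, unless they lie on the boundary. We apply Proposition \ref{p:asymp} to the bases with $|v|\geq\delta P$ and Proposition \ref{p:cusp} to the others, and then let $\delta\to0$. Together with Lemma \ref{l:local}, this gives
\begin{equation}\label{eq:all}
\lim_{P\to\infty}\frac{\#\cL(P)}{P^{2s}}=\frac{\fS\mu_\infty(\mathcal{F})}{4}=\zeta(s)\zeta(s-1)\,c,\qquad c=\frac{\tau_\infty}s\prod_{p<\infty}\Big(1-\frac1p\Big)\tau_p.
\end{equation}

The points counted by $N(X^\circ,P^{2s})$ correspond to the primitive lattices in $\cL(P)$. The sublattices of a rank two lattice have Dirichlet series $\zeta(z)\zeta(z-1)$. Writing $\sum_db(d)d^{-z}$ for its reciprocal, we therefore have
$$
N(X^\circ,P^{2s})=\sum_{d\geq1}b(d)\,\#\cL(P/\sqrt d).
$$
Since $s\geq3$, the series $\sum_d|b(d)|d^{-s}$ converges. Also $\#\cL(P)\ll P^{2s}$ for all $P>0$. Dominated convergence and \eqref{eq:all} now yield $N(X^\circ,B)\sim cB$.

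It remains to check that $c=c_X$. The variety of pairs consisting of a plane in $X$ and a line inside it is the projectivisation of a rank two vector bundle on $X$. Over $\PP^{n-1}\setminus\PP(D)$, it is also the projectivisation of the bundle with fibres $E_v^\perp/\langle v\rangle$. Hence $X$ is stably rational over $\QQ$. In particular it has rational points, it satisfies weak approximation, and its Brauer group is that of $\QQ$.

The Picard group is $\ZZ$, with trivial Galois action and $-K_X=\mathcal{O}(s)$. Thus the effective cone constant is $\alpha(X)=1/s$, the cohomological factor is $1$, and the convergence factors come from $\zeta(z)$, which has residue $1$. Peyre's constant \cite{Peyre} is therefore
$$
c_X=\frac{\tau_\infty}s\prod_{p<\infty}\Big(1-\frac1p\Big)\tau_p=c,
$$
and it is positive because $X(\QQ)\neq\emptyset$. This completes the proof of Theorem \ref{t:main}.

\end{document}
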